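# The Cyclic Coloring Conjecture holds for maximum face size at least 90

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Cyclic Coloring Conjecture states that the vertices of a plane graph with maximum face size $\Delta^*$ can be colored with $\lfloor 3\Delta^*/2\rfloor$ colors so that vertices on a common face get distinct colors. It was known only for $\Delta^*\in\{3,4,6\}$. We prove it for every $\Delta^*\ge 90$, and we show that $\lfloor 3\Delta^*/2\rfloor+11$ colors always suffice. We also prove that the cyclic chromatic number exceeds its fractional relaxation by at most an absolute constant. From this we deduce a conjecture of Borodin, Broersma, Glebov and van den Heuvel. No computer assistance is used.

## 1. Introduction

A *cyclic coloring* of a plane graph $G$ gives distinct colors to any two vertices incident with a common face. The least number of colors in such a coloring is $\chi_c(G)$. Let $\Delta^*$ be the maximum number of vertices incident with a face; we assume $\Delta^*\ge3$. Let $k^*$ be the maximum number of vertices shared by two faces.

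Borodin's Cyclic Coloring Conjecture [3] asserts that $\chi_c(G)\le\lfloor 3\Delta^*/2\rfloor$. Subdivided triangular prisms show that this would be best possible.

### Previous results

The conjecture was known in three cases:

- $\Delta^*=3$, which is the Four Color Theorem [2];
- $\Delta^*=4$, due to Borodin [3];
- $\Delta^*=6$, due to Hebdige and Král' [8].

Ore and Plummer [13] proved the general bound $2\Delta^*$. It was improved to $\lfloor9\Delta^*/5\rfloor$ by Borodin, Sanders and Zhao [5], and to $\lceil5\Delta^*/3\rceil$ by Sanders and Zhao [14]. Amini, Esperet and van den Heuvel [1], extending [7], proved the asymptotic bound $(3/2+o(1))\Delta^*$. Jendrol' and Soták [10] reduced the conjecture to subdivisions of 3-connected graphs and verified it for several families of them.

Very recently, Lu and Wang [11] proved Wegner's conjecture on squares of planar graphs for sufficiently large maximum degree. Applied to the vertex–face incidence graph, their theorem gives $\chi_c(G)\le\lfloor3D/2\rfloor+1$, provided that $D$ bounds both the face sizes and the vertex degrees and exceeds an unspecified constant.

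Borodin, Broersma, Glebov and van den Heuvel [4] proved $\chi_c(G)\le\Delta^*+3k^*+2$ for $\Delta^*,k^*\ge4$. They conjectured that $\chi_c(G)\le\Delta^*+k^*$ when $\Delta^*$ and $k^*$ are large enough.

### New results

**Theorem 1.** *Every plane graph $G$ satisfies*
$$\chi_c(G)\le\max\{\lfloor 3\Delta^*/2\rfloor,\ \Delta^*+45\}.$$
*In particular, the Cyclic Coloring Conjecture holds for every $\Delta^*\ge90$. Moreover, $\chi_c(G)\le\lfloor3\Delta^*/2\rfloor+11$ for every $\Delta^*$.*

The cases $\Delta^*=5$ and $7\le\Delta^*\le89$ remain open.

Let $\chi_c^f(G)$ be the fractional chromatic number of the graph on $V(G)$ in which two vertices are adjacent when they share a face.

**Theorem 2.** *There is an absolute constant $C'$ such that $\chi_c(G)\le\chi_c^f(G)+C'$ for every plane graph $G$.*

**Theorem 3.** *There is an absolute constant $\kappa_0$ such that $\chi_c(G)\le\Delta^*+\max\{k^*,\kappa_0\}$ for every plane graph $G$.*

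Theorem 3 proves the conjecture from [4].

### Method

As in [1, 7, 10], we regard a vertex lying on exactly two faces as an edge of a multigraph whose vertices are the faces. In a minimal counterexample this multigraph has no dense subsets, so it can be edge-colored with about $\Delta^*$ colors. (Dense triangles also receive separate treatment in [11].)

We then color the other vertices, allowing a few conflicts, uncolor the conflicting vertices, and finish with fresh colors. This scheme is familiar from total coloring; see [12]. The main new step is an exchange argument that spreads the uncolored vertices so that every face contains few of them.

## 2. Systems and tools

A *system* is a finite simple planar bipartite graph $I$ whose two classes are called *nodes* and *items*. We treat an item $x$ as the set of its neighboring nodes, although different items may have the same set. We say that $x$ is *at* $u$ if $u\in x$.

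Two items *conflict* if they are at a common node. A *coloring* of $I$ gives distinct colors to conflicting items, and $\chi(I)$ is the least number of colors needed. A *$\Delta$-system* is a system in which every node has degree at most $\Delta$. Throughout, $\Delta\ge3$.

The faces and vertices of a plane graph $G$, taken as nodes and items respectively, form a $\Delta^*$-system $I$ with $\chi(I)=\chi_c(G)$. We therefore work with systems.

An item of size two is a *link*, and an item of size at least three is a *branch item*. The links form a loopless multigraph on the nodes.

We use the Goldberg–Seymour theorem, proved by Chen, Jing and Zang. Here $e_H(S)$ is the number of edges of $H$ with both ends in $S$.

**Theorem A** ([6]). *Every loopless multigraph $H$ satisfies $\chi'(H)\le\max\{\Delta(H)+1,\lceil\Gamma(H)\rceil\}$, where $\Gamma(H)$ is the maximum of $2e_H(S)/(|S|-1)$ over vertex sets $S$ of odd size at least three (and is zero if there are none).*

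The next lemma is a form of the Ore–Plummer bound.

**Lemma 4.** *Let $d\ge3$. A $d$-system with $n\ge1$ items has fewer than $dn$ conflicting pairs. Hence its items can be ordered so that each conflicts with at most $2d-1$ earlier ones, and it is $2d$-colorable.*

*Proof.* Assume $n\ge3$ and delete the nodes of degree at most one. Euler's formula for bipartite planar graphs gives $\sum_u(\deg u-2)<2n$.

Replace each node of degree $j$ by a triangulated polygon on its $j$ items, or by an edge if $j=2$. The result is planar, so it accounts for fewer than $3n$ conflicting pairs. The number of pairs left over at a node of degree $j$ is
$$\binom j2-(2j-3)=\frac{(j-2)(j-3)}2\le\frac{d-3}2\,(j-2).$$
The total is thus less than $3n+(d-3)n=dn$. Applying this to every subset of the items gives the ordering. ∎

**Lemma 5.** *Let $K_0$ be a set of $h=\lfloor\Delta/2\rfloor$ colors. Let $H$ be a loopless multigraph in which each vertex $u$ has a set $P(u)\subseteq K_0$ with $d_H(u)+|P(u)|\le\Delta$. Then $H$ has a proper edge-coloring, using $K_0$ and $\Delta$ further colors, in which no edge at any vertex $u$ has a color from $P(u)$.*

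*Proof.* Take a maximal partial edge-coloring from $K_0$ that respects the sets $P(u)$. Let $H'$ consist of the uncolored edges, and put $\sigma(u)=\Delta-d_{H'}(u)\ge0$.

Say that $u$ *sees* a color of $K_0$ if that color lies in $P(u)$ or appears on an edge at $u$. Then $u$ sees at most $\sigma(u)$ colors. By maximality, every color of $K_0$ is seen by an end of each edge of $H'$, and hence by two vertices of each triangle of $H'$. Therefore
$$\sigma(u)+\sigma(v)\ge h\ \text{ for each edge }uv,\qquad \sigma(u)+\sigma(v)+\sigma(w)\ge2h\ \text{ for each triangle }uvw.\tag{1}$$

It suffices to show that $H'$ is $\Delta$-edge-colorable. Suppose it is not. Deleting edges preserves (1), so we may assume that $H'-e$ is $\Delta$-edge-colorable for some edge $e=uv$. Given such a coloring, let $m(w)$ be the set of colors missing at $w$. The sets $m(u)$ and $m(v)$ are nonempty and disjoint.

Choose $\alpha\in m(u)$ and $\beta\in m(v)$. Let $vy$ be the edge of color $\alpha$ at $v$, and $ux$ the edge of color $\beta$ at $u$. Vizing's fan argument gives the following, for every such coloring and every such choice.

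$(*)$ *The sets $m(x)$ and $m(y)$ are disjoint from $m(u)\cup m(v)$.*

We recall the argument for $y$; the one for $x$ is symmetric. If a color is missing at both $v$ and $y$, use it on $vy$ and give $e$ the color $\alpha$, a contradiction. Now let $\gamma\in m(u)\cap m(y)$. The $\beta\gamma$-path from $v$ ends at $u$, since otherwise swapping its colors would let us color $e$. Swapping the $\beta\gamma$-path from $y$ therefore makes $\beta$ missing at both $v$ and $y$, which is the previous case. This proves $(*)$.

Next suppose that $x\ne y$ and $\gamma\in m(x)\cap m(y)$. By $(*)$, $\gamma\notin m(u)\cup m(v)$. By (1), $|m(u)|+|m(v)|\ge h+2\ge3$, so by symmetry we may pick $\delta\in m(u)\setminus\{\alpha\}$. Each of $u,x,y$ misses exactly one of $\gamma,\delta$. Hence one of the $\gamma\delta$-paths starting at $x$ and at $y$ does not end at $u$. Swapping that path leaves the colors $\alpha,\beta$ untouched and contradicts $(*)$.

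So distinct vertices of $\{u,v,x,y\}$ have disjoint sets of missing colors. Apply (1) to the triangle $uvx$ if $x=y$, and to the edges $ux$ and $vy$ otherwise. Since $e$ is uncolored, these sets have total size at least $2h+2>\Delta$, a contradiction. ∎

## 3. Minimal counterexamples

For a set $S$ of nodes, let $E(S)$ be the set of links with both nodes in $S$.

**Proposition 6.** *Let $k\ge\lfloor3\Delta/2\rfloor$. Suppose that $I$ is a $\Delta$-system with $\chi(I)>k$, chosen with the fewest nodes and, subject to that, the fewest items. Then:*

*(a) every item has size at least two;*

*(b) any two nodes have at most two common branch items;*

*(c) $2|E(S)|\le\Delta(|S|-1)$ for every nonempty set $S$ of nodes.*

*Proof.* (a) An item of size at most one can be deleted and colored last.

(b) We adapt the cutting argument of [10]. Embed $I$ in the sphere, and suppose that nodes $f,g$ have three common branch items. The three paths from $f$ to $g$ through these items divide the sphere into three regions. If all other nodes lay in one region, the item not on its boundary would have size two. Hence some 4-cycle $fxgy$ has nodes strictly on both sides.

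For $i=1,2$, let $A_i$ and $B_i$ be the sets of items strictly on side $i$ that are at $f$ and at $g$, respectively. The four sizes sum to at most $2\Delta-4$. Exchanging $f$ and $g$ if necessary, we may assume that $|A_1|+|B_2|\le\Delta-2$.

Form $I_1$ by deleting everything strictly on side 2 and reinserting the items of $B_2$ as links $fg$. Form $I_2$ by deleting everything strictly on side 1 and reinserting the items of $A_1$ as links $fg$. Both are $\Delta$-systems with fewer nodes, so both are $k$-colorable.

Their common items are $A_1\cup B_2\cup\{x,y\}$. These are all at $f$ in $I_1$ and all at $g$ in $I_2$. After permuting colors, the two colorings therefore agree on them. Every item at $g$ in $I$ is at $g$ in $I_1$, and every item at $f$ in $I$ is at $f$ in $I_2$. Each other node keeps all its items in one of the two systems. So the union of the two colorings is a $k$-coloring of $I$, a contradiction.

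(c) Let $d_S(u)$ be the number of links of $E(S)$ at $u$. If (c) fails, then
$$\sum_{u\in S}(\Delta-d_S(u))<\Delta.$$
The same inequality holds for each component of the multigraph $(S,E(S))$, and it cannot hold for a single node. We may thus assume that this multigraph is connected and that $|S|\ge2$.

Let $Y$ be the set of items outside $E(S)$ that meet $S$. Then $\sum_{y\in Y}|y\cap S|<\Delta$. Contract $S\cup E(S)$ to one node and delete parallel edges. The result is a $\Delta$-system with fewer nodes. It yields a $k$-coloring of $I-E(S)$ in which the items of $Y$ have distinct colors.

It now suffices to $k$-color $E(S)\cup Y$ so that the colors are distinct at each node of $S$ and distinct on $Y$. A permutation of colors then makes the two colorings agree on $Y$, and their union colors $I$.

Let $Y_2=\{y\in Y:|y\cap S|\ge2\}$. Then $|Y_2|\le\lfloor\Delta/2\rfloor$, so we can give its items distinct colors from a set $K_0$ of size $\lfloor\Delta/2\rfloor$. Add a new vertex $z$ to the multigraph $(S,E(S))$. Represent each item of $Y\setminus Y_2$ by an edge from its node in $S$ to $z$.

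For $u\in S$, let $P(u)$ be the set of colors on the items of $Y_2$ at $u$. Let $P(z)$ be the set of all colors on $Y_2$. Lemma 5 applies and gives the required coloring with $\lfloor3\Delta/2\rfloor\le k$ colors, a contradiction. ∎

## 4. Proof of Theorem 1

**Proposition 7.** *Let $I$ be a $\Delta$-system satisfying (a) and (b) of Proposition 6, and suppose that its links can be colored with $\Delta+5$ colors. If $L\ge13$ is an integer with $(L+8)(L+9)\ge6\Delta$, then $\chi(I)\le\Delta+L+30$.*

*Proof.* Let $K$ be a set of $\Delta+5$ colors, and put $\rho=L+12$.

**Step 1: owners and guests.** Let $p(u)$ be the number of branch items at $u$. For a set $T$ of nodes, let $B(T)$ be the set of branch items meeting $T$.

In the subgraph of $I$ induced by $T\cup B(T)$, contract each item into one of its nodes. This gives a loopless planar multigraph on $T$, whose edge multiplicities are at most two by (b). Counting its edges gives
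$$\sum_{u\in T}p(u)-|B(T)|=\sum_{x\in B(T)}(|x\cap T|-1)\le6|T|.$$
By Hall's theorem, we can assign to each node $u$ exactly $\max\{0,p(u)-6\}$ branch items at $u$, with no item assigned twice. We say that $u$ *owns* these items.

The other branch items at $u$ are its *guests*. The links at $u$ and the items owned by $u$ are its *residents*. Every node has at most six guests, and a node that owns an item has exactly six.

**Step 2: an initial partial coloring.** Color the links from $K$. Leave the branch items without an owner uncolored.

The incidences between nodes and their guests form a 6-system. By Lemma 4, we can order the owned items so that each is a guest at a common node with at most 11 earlier ones. In this order, give each owned item a color that differs from the colors of those earlier items and of the other residents of its owner. At most $11+(\Delta-7)<|K|$ colors are forbidden, so this is possible.

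At each node, the residents now have distinct colors, and so do the colored guests. Simultaneously for all nodes $u$, uncolor every resident of $u$ that has the color of a guest of $u$. The remaining partial coloring is proper, and each node has caused at most six items to be uncolored.

Define a *state* to be a proper partial coloring from $K$ together with a *tail* for each uncolored link and each uncolored owned item, subject to two conditions:

- each such item is a resident of its tail;
- each node is the tail of at most six items.

We have just shown that a state exists. The *head* of an uncolored link is its node other than the tail. Let $\operatorname{in}(u)$ be the number of uncolored links with head $u$. The *load* $\lambda(u)$ is the number of uncolored items at $u$. In every state,
$$\lambda(u)\le12+\operatorname{in}(u).\tag{2}$$

**Step 3: there is a state with all loads at most $\rho$.** Call a state *optimal* if it minimizes the number of uncolored links and, subject to that, the *excess* $\sum_u\max\{0,\lambda(u)-\rho\}$.

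A *shift* is a pair $(e,\alpha)$ in which $e$ is an uncolored link, say with tail $u$ and head $v$, and $\alpha\in K$ appears neither at $v$ nor on a guest of $u$. To perform the shift, color $e$ with $\alpha$. If a resident $f$ of $u$ had color $\alpha$, uncolor $f$ and give it the tail $u$. The result is again a state.

In an optimal state, $f$ must exist and be a link, since otherwise the number of uncolored links would drop. Write $f=uw$. Then $w\ne v$, because $\alpha$ did not appear at $v$. The shift lowers $\lambda(v)$ by one, raises $\lambda(w)$ by one, and changes no other load. We write $v\Rightarrow w$ if such a shift exists.

*Claim. No optimal state has a sequence $v_0\Rightarrow v_1\Rightarrow\dots\Rightarrow v_j$ with $\lambda(v_0)>\rho$ and $\lambda(v_j)<\rho$.*

Suppose otherwise, and choose the state and the sequence with $j$ minimum. Then the $v_i$ are distinct, and $\lambda(v_i)=\rho$ for $0<i<j$. Let $(e_i,\alpha_i)$ be a shift witnessing $v_i\Rightarrow v_{i+1}$. Let $u_i$ be the tail of $e_i$, and let $f_i=u_iv_{i+1}$ be the link that this shift would uncolor.

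Perform $(e_0,\alpha_0)$. If $j=1$, the excess decreases, a contradiction. If $j>1$, the new state is optimal and $\lambda(v_1)>\rho$. The only node at which a color has newly appeared is $v_0$, and no guest has changed. Thus $(e_i,\alpha_i)$ is still a shift for each $i\ge1$.

If $f_i=f_0$ for some $i\ge1$, then $\alpha_i=\alpha_0$, and $u_i=v_1$ because $v_{i+1}\ne v_1$. But then $\alpha_i$ no longer appears at $u_i$, which contradicts optimality. Hence each $f_i$ with $i\ge1$ keeps its color, and $v_1\Rightarrow\dots\Rightarrow v_j$ holds in the new state. This contradicts the minimality of $j$ and proves the claim.

Now fix an optimal state and suppose that $\lambda(v_0)>\rho$ for some node $v_0$. Let $Z$ consist of $v_0$ and all nodes reachable from it under $\Rightarrow$. By the claim, every node of $Z$ has load at least $\rho$. We count in two ways the shifts whose link has its head in $Z$.

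By (2), each $v\in Z$ is the head of at least $L$ uncolored links, and $v_0$ is the head of more than $L$. At most $\Delta-\rho$ colors appear at $v$. So each of these links belongs to at least $(\Delta+5)-(\Delta-\rho)-6=L+11$ shifts. The number of shifts therefore exceeds $L(L+11)|Z|$.

On the other hand, each of these shifts determines a pair $(w,f)$, where $w\in Z$ and $f=uw$ is the colored link that it would uncolor. There are at most $(\Delta-\rho)|Z|$ such pairs. A pair determines both the color $\alpha$ and the tail $u$, so it arises from at most six shifts. Consequently
$$L(L+11)<6(\Delta-L-12).$$
This says that $(L+8)(L+9)<6\Delta$, contrary to the hypothesis. So all loads in an optimal state are at most $\rho$.

**Step 4: coloring the remaining items.** Let $R$ be the set of uncolored items in an optimal state. We show that every nonempty $R'\subseteq R$ contains an item that conflicts with at most $L+24$ other items of $R'$.

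If $R'$ contains no link, then each node has at most 12 items of $R'$. Lemma 4 gives an item with at most 23 conflicts.

Otherwise, let $i(u)$ and $o(u)$ count the links of $R'$ with head $u$ and with tail $u$, respectively. At most $\min\{\rho,12+i(u)\}$ items of $R'$ are at $u$. Summing over the links of $R'$,
$$\sum_{uv}\left(\frac{o(u)}{i(u)+o(u)}+\frac{o(v)}{i(v)+o(v)}\right)=\sum_uo(u).$$
The right side is the number of links in $R'$, so some summand on the left is at least 1. For the corresponding link $uv$, this rearranges to
$$i(u)\,i(v)\le o(u)\,o(v)\le36.$$
If $\min\{i(u),i(v)\}\le2$, this link has at most $13+(\rho-1)=L+24$ conflicts in $R'$. Otherwise $i(u)+i(v)\le15$, and it has at most $22+15\le L+24$ conflicts.

Hence $R$ can be colored greedily with $L+25$ new colors. In total we have used $\Delta+L+30$ colors. ∎

**Proof of Theorem 1.** Let $L\ge13$ be an integer with $(L+8)(L+9)\ge6\Delta$. We claim that every $\Delta$-system satisfies
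$$\chi(I)\le\max\{\lfloor3\Delta/2\rfloor,\ \Delta+L+30\}.\tag{3}$$
A minimal counterexample satisfies (a)–(c) of Proposition 6. By (c) and Theorem A, its links are $(\Delta+1)$-colorable. Proposition 7 then gives a contradiction.

Take $L=\max\{15,\lfloor\Delta/2\rfloor-30\}$. Then $\Delta\le2L+61$, and
$$(L+8)(L+9)-6(2L+61)=L^2+5L-294>0.$$
So (3) shows that every $\Delta$-system satisfies
$$\chi(I)\le\max\{\lfloor3\Delta/2\rfloor,\ \Delta+45\}.\tag{4}$$
For $\Delta\ge90$ the maximum equals $\lfloor3\Delta/2\rfloor$.

It remains to check the bound $\lfloor3\Delta^*/2\rfloor+11$.

- For $\Delta^*\ge78$ it follows from (4).
- For $65\le\Delta^*\le77$, use (3) with $L=13$, and note that $\Delta^*+43\le\lfloor3\Delta^*/2\rfloor+11$.
- For $\Delta^*\le64$, use the Sanders–Zhao bound [14], since $\lceil5\Delta^*/3\rceil-\lfloor3\Delta^*/2\rfloor\le(\Delta^*+7)/6<12$. ∎

## 5. Proof of Theorem 2

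We use the bound $\operatorname{col}_r\le5r+1$ on the strong coloring numbers of planar graphs, with $r=4$.

**Theorem B** ([9]). *The vertices of a planar graph have a linear order with the following property. For a vertex $p$, let $W(p)$ be the set of vertices $q<p$ joined to $p$ by a path of length at most four whose internal vertices are all greater than $p$. Then $|W(p)|\le20$ for every $p$.*

In particular, on any walk of length at most four starting at $p$, the first vertex smaller than $p$, if there is one, lies in $W(p)$.

**Proposition 8.** *There is an absolute positive integer $C$ with the following property. In every $\Delta$-system $I$, one can choose two nodes from each item of size at least two so that the planar multigraph $M$ formed by these pairs satisfies*
$$\chi(I)\le\max\{\Delta,\chi'(M)\}+C.$$

*Proof.* Ignore items of size zero. Order all vertices of $I$, both nodes and items, as in Theorem B.

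For an item $x$, let $a(x)$ be its least node and $b(x)$ its second least node, if there is one. These are the *ends* of $x$. Its other nodes are *extra*. Let $M$ have one edge $a(x)b(x)$ for each item $x$ of size at least two, and put $k=\max\{\Delta,\chi'(M)\}$.

Edge-color $M$ with $k$ colors and extend greedily to the items of size one. This gives an assignment $\varphi$ of $k$ colors in which items with a common end have different colors.

Call $x$ *exposed* if some extra node of $x$ belongs to an item $y$ with $a(y)<a(x)$. Call $x$ *special at $u$* if $u$ is an extra node of $x$, or if $x$ is exposed and $u=b(x)$. Put $c=1200$.

**Claim 1.** *At most $c$ items are special at any node $u$.*

At most 20 items at $u$ are smaller than $u$. Consider the special items $x>u$.

If $u$ is extra for $x$, then $a(x),b(x)\in W(u)$. Three nodes have at most two common items, since $I$ contains no $K_{3,3}$. So this case accounts for at most $2\binom{20}2=380$ items.

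Now let $u=b(x)$, and suppose that $x$ is exposed through an extra node $t$ and an item $y$. Then $a(x)\in W(u)$. On the walk $u,x,t,y,a(y)$, the first vertex $q$ smaller than $u$ is $y$ or $a(y)$, and $q\in W(u)$.

Suppose that three items $x_1,x_2,x_3$ give the same pair $(a(x),q)=(a,q)$. Their subwalks from $t_i$ to $q$ form a connected subgraph. This subgraph avoids $u,a,x_1,x_2,x_3$, because $t_i>u>a>a(y_i)$. Contracting it produces a $K_{3,3}$, which is impossible. So this case accounts for at most $2\cdot20^2=800$ items, and the claim follows.

**The procedure.** Process the nodes in increasing order. At the turn of a node $a$, we *settle* every item $x$ with $a(x)=a$: it either receives a final color or is *rejected*. An unsettled item $x$ is *blocked at* $u\in x$ if $\varphi(x)$ is the final color of an item at $u$. With blocking evaluated at the start of the turn, apply these rules in order.

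1. Each item that is not blocked anywhere receives the final color $\varphi(x)$.
2. Each item blocked at $a$ is rejected.
3. Each remaining item in turn receives any of the $k$ colors that keeps the final coloring proper. If there is none, it is rejected.

The final colors always form a proper partial coloring. An item handled by Rule 3 is blocked at $b(x)$ or at an extra node, and in the latter case it is exposed.

For a node $u$, let $\beta(u)$ count the unsettled items that have $u$ as an end and are blocked at $u$. Let $r(u)$ count the items rejected so far by Rule 3 that have $b(x)=u$ and are not special at $u$.

**Claim 2.** *At the start of every turn up to and including that of $u$, we have $\beta(u)+r(u)\le c$.*

We show that $\beta(u)+r(u)$ is at most the number of settled items that are special at $u$. This holds initially. Consider an item $x$ at $u$ that is settled before the turn of $u$. Its final color, if it gets one, blocks at $u$ at most one item with end $u$. If $x$ is special at $u$, the bound increases by one and covers this.

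Otherwise $u=b(x)$ and $x$ is not exposed. Under Rule 1, the color $\varphi(x)$ blocks no other item with end $u$. Under Rule 2, neither count increases. Under Rule 3, $x$ was blocked at $u$ and now leaves the count $\beta(u)$. This compensates either for its rejection or for the one item it may block. Claim 2 now follows from Claim 1.

Two consequences will be used. First, Rule 2 rejects at most $c$ items per turn. Second, at the turn of $a$, each node $u>a$ belongs to at most $2c$ items handled by Rule 3, since each such item is special at $u$ or counted by $\beta(u)$.

**Claim 3.** *Rule 3 rejects at most $103c+20$ items per turn.*

Consider the end of the turn of $a$. Let $Y$ be the set of items $x>a$ rejected by Rule 3 in this turn, and let $\ell=|Y|$. At most 20 items at $a$ are smaller than $a$, so it suffices to show that $\ell\le103c$. Since $k\ge\Delta$, there is a set $A$ of $\ell$ colors that do not appear as final colors at $a$.

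For each $x\in Y$ and $\alpha\in A$, choose an item $y$ of final color $\alpha$ and a node $u\in x\cap y$. These exist because $x$ was rejected. The item $y$ is not at $a$, so $a(y)<a<u$. The walk $a,x,u,y,a(y)$ shows that $y$ or $a(y)$ lies in $W(a)$. Each vertex of $W(a)$ accounts for at most one item $y$ of each color. Hence the set $Y'$ of chosen items has size at most $20\ell$.

We have obtained $\ell^2$ distinct pairs $(x,y)$. At most $2c|Y'|\le40c\ell$ of them have $u=b(y)$. In all the others, $u$ is extra for $y$.

Keep only the incidences of $Y$ with nodes other than $a$, and the incidences of $Y'$ with their extra nodes. This is a $3c$-system with at most $21\ell$ items. By Lemma 4, it has at most $63c\ell$ conflicting pairs. Thus $\ell^2\le103c\ell$, which proves the claim.

**Completion.** Each rejected item $x$ at a node $u$ falls into one of the following classes.

- Those with $a(x)=u$. There are at most $104c+20$.
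- Those special at $u$. There are at most $c$.
- Those with $b(x)=u$ that are not special at $u$ and were rejected by Rule 3. There are at most $c$.
- Those with $b(x)=u$ that were rejected by Rule 2. Here $x$ or $a(x)$ lies in $W(u)$, so there are at most $20+20c$.

The rejected items therefore form a $(126c+40)$-system. By Lemma 4, they can be colored with $C=2(126c+40)$ new colors. ∎

**Proof of Theorem 2.** Apply Proposition 8 to the system of $G$, with $\Delta=\Delta^*$. The items at a node pairwise conflict, so $\Delta^*\le\chi_c^f(G)$.

For an odd set $S$ of nodes, a conflict-free set of items includes at most $(|S|-1)/2$ edges of $M[S]$. Hence $\Gamma(M)\le\chi_c^f(G)$. Theorem A now gives $\chi_c(G)\le\chi_c^f(G)+C+1$. ∎

## 6. Proof of Theorem 3

Let $\kappa\ge\kappa_0:=100C$ be an integer. We show that every $\Delta$-system in which any two nodes have at most $\kappa$ common items is $(\Delta+\kappa)$-colorable.

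If $\Delta\le2\kappa$, this follows from (4). So let $\Delta>2\kappa$, and let $I$ be a counterexample with the fewest nodes, embedded in the sphere.

**Finding a dense triple.** The multigraph $M$ of Proposition 8 is planar. It has maximum degree at most $\Delta$ and edge multiplicities at most $\kappa$, and $\chi'(M)>\Delta+\kappa-C$. By Theorem A, some set $S$ of odd size $n\ge3$ satisfies
$$\gamma:=\frac{2e_M(S)}{n-1}>\Delta+\kappa-C.$$
Since $\gamma\le\Delta+\Delta/(n-1)$, we get $\Delta>(n-1)(\kappa-C)$. Hence $\gamma>n(\kappa-C)\ge0.99\,n\kappa$.

Planarity gives $\gamma\le6\kappa(n-2)/(n-1)$. This equals $4.5\kappa$ for $n=5$ and is always less than $6\kappa$. Therefore $n=3$.

It follows that $\Delta+\kappa-C<e_M(S)\le3\kappa$. So $\Delta<2\kappa+C$, and
$$\sum_{u\in S}\deg_I(u)-2e_M(S)<\Delta-2\kappa+2C<3C.$$
In particular, fewer than $3C$ items have exactly one node in $S$.

**Each pair in $S$ has at most $6C$ common branch items.** Write $S=\{u,v,w\}$. We may assume that $u$ and $v$ have at least two common items. The paths from $u$ to $v$ through all their common items divide the sphere into regions bounded by 4-cycles. One region contains $w$.

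Consider any other region that has a node in its interior. We claim that its interior also contains an item at $u$ or at $v$. If not, use minimality to color separately the two subsystems on the two sides of its boundary, each including the boundary. Permute colors so that they agree on the two boundary items. The union colors $I$, a contradiction.

Such an interior item has exactly one node in $S$. Hence at most $3C$ regions contain a node, counting the one that contains $w$. Every common branch item of $u$ and $v$ lies on the boundary of one of these regions. So there are at most $6C$ such items.

**Reducing the triple.** Let $Y$ be the set of items outside $E(S)$ that meet $S$. We have shown that $|Y|\le3C+18C\le\kappa$. Each pair in $S$ is joined by at least $e_M(S)-2\kappa-6C>\kappa-7C>0$ links, so $S\cup E(S)$ is connected.

Contract $S\cup E(S)$ to one node. This node has degree $|Y|\le\kappa$, so the smaller system satisfies the same hypotheses. By minimality, $I-E(S)$ has a $(\Delta+\kappa)$-coloring in which the items of $Y$ have distinct colors.

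Call a color *available* for a link of $E(S)$ if it appears at neither of its nodes. We verify Hall's condition for giving the links of $E(S)$ distinct available colors. Let $F\subseteq E(S)$ be nonempty.

If $F$ uses at most two of the three pairs in $S$, then its links share a node, so $|F|\le\Delta$. At least $\Delta+\kappa-|Y|\ge\Delta$ colors are available for each of them.

Suppose that $F$ uses all three pairs. A color unavailable for every link of $F$ appears at two or more nodes of $S$. Since the colors on $Y$ are distinct, it is the color of a single item of $Y$ having at least two nodes in $S$. At most $3\kappa$ items have two or more nodes in $S$, and these include all of $E(S)$. So the number of colors available for some link of $F$ is at least
$$\Delta+\kappa-(3\kappa-|E(S)|)\ge|E(S)|\ge|F|.$$

By Hall's theorem the coloring extends to $I$. This contradiction proves Theorem 3. ∎
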